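\documentclass[10pt]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}

\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prp}[thm]{Proposition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{ntn}[thm]{Notation}

\newcommand{\C}{\mathbb{C}}
\newcommand{\N}{\mathbb{Z}_{>0}}
\newcommand{\ep}{\varepsilon}
\newcommand{\ph}{\varphi}
\newcommand{\Ell}{\operatorname{Ell}}
\newcommand{\Def}{\operatorname{Def}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\Imag}{\operatorname{Im}}

\title{The sharp range of the classification of $L^p$ AF algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $p \in [1,\infty)$ and $\lambda \geq 1$. Call a Banach algebra
$\lambda$-locally spatial if it is locally approximated by images of
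finite direct sums of the algebras $L(l^p_d)$ under homomorphisms of
norm less than $\lambda+\ep$, for every $\ep>0$. We extend the
classification theorem of Phillips and Viola and find exactly where it
stops.
\begin{itemize}
\item
Separable $1$-locally spatial algebras are classified up to isometric
isomorphism by their scaled preordered $K_0$-groups.
\item
For every $\lambda>1$, the invariant of any AF C*-algebra not of
type~I is shared by continuum many nonisomorphic amenable
$\lambda$-locally spatial $L^p$ operator algebras. Isomorphism of these
algebras is not Borel reducible to any Polish group action.
\end{itemize}
For $p=2$ we obtain simple separable amenable operator algebras which
are not isomorphic to C*-algebras. This answers the question left open
by Choi, Farah, and Ozawa.
\end{abstract}

\maketitle

\section{Introduction}

Elliott~\cite{Ell} proved that an AF C*-algebra is determined by its
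scaled ordered $K_0$-group. Phillips and Viola~\cite{PV} proved the
same for spatial $L^p$ AF algebras, $p \neq 2$. These are the direct
limits of finite direct sums of the algebras $L(l^p_d)$ under
contractive homomorphisms which send identities to hermitian
idempotents. For such algebras, isomorphism of the invariants is
equivalent to each of ring isomorphism, Banach algebra isomorphism,
isometric isomorphism, and completely isometric isomorphism. Later work
on isometric isomorphisms and contractive embeddings, in the setting of
groupoid algebras, includes \cite{CGT} and~\cite{GG}.

Some condition on the norms is needed. Phillips~\cite{Ph} constructed
uncountably many nonisomorphic $L^p$ UHF algebras with the same
K-theory, as infinite tensor products twisted by diagonal similarities.
Gardella and Lupini~\cite{GL} showed that such algebras cannot be
classified by countable structures. However, an algebra in this family
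is amenable only when it is isomorphic to the spatial one~\cite{Ph}.
These results therefore leave open whether K-theory classifies amenable
$L^p$ AF algebras, or at least those whose finite dimensional pieces
are distorted by a uniformly bounded amount. For $p=2$ this is related
to the question of whether every amenable operator algebra is
isomorphic to a C*-algebra. That question has a positive answer for
commutative algebras~\cite{MP}. Choi, Farah, and Ozawa~\cite{CFO} found
a nonseparable counterexample and asked for a separable one. To our
knowledge none has been found.

We measure distortion by a number $\lambda \geq 1$, using the
$\lambda$-locally spatial algebras of Definition~\ref{D_Local}, and
show that classification holds exactly when $\lambda=1$.
Theorem~\ref{T_Class} gives the full conclusion of~\cite{PV} for
separable $1$-locally spatial algebras. The hypothesis involves no
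direct system, no exactly contractive maps, no rate of convergence, and
no representation on an $L^p$ space. We prove it by showing that these
algebras are in fact spatial, an $L^p$ version of the local
characterizations of Glimm~\cite{Gli} and Bratteli~\cite{Bra}. The main
point is a perturbation theorem with bounds independent of the
dimensions.

Theorem~\ref{T_Wild} shows that classification fails for every
$\lambda>1$, every $p \in [1,\infty)$, and the invariant of every AF
C*-algebra not of type~I. The examples are amenable, and they are simple
when the C*-algebra is simple. They realize the equivalence relation
$E_1$, so even separable C*-algebras cannot serve as Borel complete
invariants for them. This strengthens the nonclassifiability of $L^p$
UHF algebras in~\cite{GL}. We do not determine which type~I invariants
admit such examples.

The simplest example is easy to describe. Let $Y$ be the set of
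finitely supported sequences in $\{-1,0,1\}$, and fix $\theta>0$. If
the nonzero entries of $y \in Y$ are, in order,
$\sigma_1,\sigma_2,\ldots,\sigma_r$, set
\begin{equation}\label{Eq_Ising}
H(y)=\theta(\sigma_1\sigma_2+\sigma_2\sigma_3+\cdots+\sigma_{r-1}\sigma_r).
\end{equation}
Let $M_3^{\otimes n}$ act on the first $n$ coordinates of the weighted
space $l^p(Y,e^{pH})$, and take the closure of the union of these
algebras. At most one term of~(\ref{Eq_Ising}) crosses any given cut,
so each $M_3^{\otimes n}$ is distorted by at most $e^{2\theta}$. On the
other hand, a term can be arbitrarily long. We will see that in a
spatial algebra, entries separated by very long gaps must contribute
almost additively to the logarithm of the weight, and that this is
incompatible with~(\ref{Eq_Ising}). Diagonal similarities are taken
from~\cite{Ph}. The idea of using uniformly bounded similarities on
subalgebras which cannot be assembled into one similarity appears
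in~\cite{CFO}, where the obstruction is an uncountable gap.

Section~\ref{S_Local} introduces locally spatial algebras.
Section~\ref{S_Stab} contains the perturbation theorem, and
Section~\ref{S_Char} the local characterization. In Section~\ref{S_Def}
we define an isomorphism invariant which measures the failure of
Kadison transitivity. The examples are constructed in
Section~\ref{S_Weight}, and their invariants are computed in
Section~\ref{S_Comp}. The main theorems are in Section~\ref{S_Class}.

\begin{ntn}
Throughout, $p \in [1,\infty)$ is fixed. Algebras are complex and
nonzero, and the identity of a unital Banach algebra has norm~$1$.
Isomorphisms of Banach algebras are bounded but need not be isometric.
We write $L(E)$ for the bounded operators on~$E$, set $M_d^p=L(l^p_d)$,
and write $\Ell(A)=(K_0(A),K_0(A)_+,\Sigma(A))$ for the scaled
preordered $K_0$-group. A spatial $L^2$ AF algebra means a separable AF
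C*-algebra.
\end{ntn}

\section{Locally spatial algebras}\label{S_Local}

In this section we define our class of algebras and prove two
elementary lemmas.

A \emph{building block} is an algebra $\bigoplus_{k=1}^N M_{d_k}^p$
with the maximum norm. We use the following facts from~\cite{PV}, for
$p \neq 2$. A homomorphism between building blocks is spatial if and
only if it is isometrically similar to a block diagonal homomorphism,
and every contractive unital homomorphism between them is spatial
(Lemmas 8.20 and 8.14 there). For $p=2$, read ``*-homomorphism'' for
``spatial homomorphism''. We also use the fact that $\Ell$ commutes
with direct limits of Banach algebras with contractive maps
(Theorem~10.7 of~\cite{PV}).

\begin{dfn}\label{D_Local}
Let $\lambda \geq 1$. A unital Banach algebra $A$ is
\emph{$\lambda$-locally spatial} if for every finite set $S \subset A$
and every $\ep>0$ there are a building block $F$ and a unital
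homomorphism $\ph \colon F \to A$ such that
\[
\|\ph\|<\lambda+\ep \qquad \text{and} \qquad
\operatorname{dist}(a,\ph(F))<\ep \quad \text{for all } a \in S.
\]
To cover the nonunital case, we apply the same term to any Banach
algebra isometrically isomorphic to a closed ideal of codimension one
in such an algebra.
\end{dfn}

By discarding summands, we may always take $\ph$ to be injective. No
lower bound on $\ph$ is required, because one is automatic. The
argument goes back to Bonsall~\cite{Bon}; compare Lemma~5.3
of~\cite{GT}.

\begin{lem}\label{L_Lower}
Let $\ph$ be an injective homomorphism from a building block $F$ to a
Banach algebra. Then $\|a\| \leq \|\ph\|^2\|\ph(a)\|$ for all $a\in F$.
\end{lem}

\begin{proof}
In a summand in which $a$ attains its norm, choose a column matrix $c$
and a row matrix $b$, both of norm~$1$, with $bac=\|a\|e_{1,1}$. The
nonzero idempotent $\ph(e_{1,1})$ has norm at least~$1$. So
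$\|a\| \leq \|\ph(b)\ph(a)\ph(c)\| \leq \|\ph\|^2\|\ph(a)\|$.
\end{proof}

The next lemma is standard.

\begin{lem}\label{L_Near}
Let $\ph$ be a unital homomorphism from a building block $F$ to a
unital Banach algebra~$A$, and let $\ep>0$. There is $\delta>0$ with
the following property. If $B \subset A$ is a closed unital subalgebra
and the images of the matrix units of $F$ are within $\delta$ of~$B$,
then $s\ph(F)s^{-1} \subset B$ for some invertible $s \in A$ with
$\|s-1\|<\ep$.
\end{lem}

\begin{proof}
We conjugate finitely many times, with estimates depending only on
$\ph$ and~$\delta$. Let $e_{i,j}^k$ be the images of the matrix units.
Suppose some of the idempotents $e_{j,j}^k$, with sum~$g$, are already
in~$B$, and let $e$ be another one. Holomorphic functional calculus
gives an idempotent $f \in (1-g)B(1-g)$ close to~$e$. Then
$fe+(1-f)(1-e)$ is close to~$1$, conjugates $e$ to~$f$, and commutes
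with the earlier idempotents. So we may assume that all $e_{j,j}^k$ are
in~$B$.

Choose $b_j^k \in e_{j,j}^kBe_{1,1}^k$ close to $e_{j,1}^k$, with
$b_1^k=e_{1,1}^k$, and $c_j^k \in e_{1,1}^kBe_{j,j}^k$ close to
$e_{1,j}^k$. The element $s=\sum_{j,k}b_j^ke_{1,j}^k$ is close to~$1$.
It conjugates $e_{j,1}^k$ to $b_j^k$ and $e_{1,j}^k$ to
$(c_j^kb_j^k)^{-1}c_j^k$, the inverse being taken in
$e_{1,1}^kBe_{1,1}^k$.
\end{proof}

\section{Almost contractive homomorphisms}\label{S_Stab}

We show that a unital homomorphism between building blocks whose norm
is close to~$1$ is close to a spatial one. In this section, $o(1)$
denotes a quantity bounded by a function of $p$ and $\delta$ alone
which tends to zero with~$\delta$.

Let $\Delta(T)$ be the diagonal part of a matrix~$T$. For
$\xi \in l^p_m$ define a functional $J\xi$ by
$\langle\zeta,J\xi\rangle
=\sum_{\xi_i \neq 0}\zeta_i\overline{\xi_i}|\xi_i|^{p-2}$.
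If $\|\xi\|=1$, then $\|J\xi\|=\langle\xi,J\xi\rangle=1$. The first
lemma quantifies the classical fact that hermitian operators on $l^p$
are diagonal. For related estimates on real $L^p$ spaces,
see~\cite{MMP}.

\begin{lem}\label{L_Herm}
Let $p \neq 2$, let $T \in M_m^p$, and suppose that
$|\Imag\langle T\xi,J\xi\rangle| \leq \eta\|\xi\|^p$ for all~$\xi$.
Then $\|T-\Delta(T)\| \leq 4c_p\eta$, where
$c_p=(1+2^{p+1})/|2-2^{p-1}|$.
\end{lem}

\begin{proof}
Let $\xi$ and $\zeta$ be disjointly supported unit vectors. Set
$\alpha=\langle T\zeta,J\xi\rangle$ and
$\beta=\langle T\xi,J\zeta\rangle$. For $r>0$ and $|w|=1$ we have
$J(\xi+rw\zeta)=J\xi+r^{p-1}\overline{w}J\zeta$. Applying the
hypothesis to $\xi \pm rw\zeta$ and subtracting gives
$|\Imag(rw\alpha+r^{p-1}\overline{w}\beta)| \leq \eta(1+r^p)$. Since
$w$ is arbitrary,
\[
|r\alpha-r^{p-1}\overline{\beta}| \leq \eta(1+r^p).
\]
Take $r=1$ and $r=2$ and eliminate $\beta$, getting
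$|\alpha| \leq c_p\eta$.

Let $P$ be a coordinate projection and let $\zeta$ be a unit vector in
its kernel with $PT\zeta \neq 0$. Taking $\xi=PT\zeta/\|PT\zeta\|$
gives $\alpha=\|PT\zeta\|$. Hence $\|PT(1-P)\| \leq c_p\eta$. The
average of $PT(1-P)$ over all $P$ is $\frac14(T-\Delta(T))$.
\end{proof}

\begin{lem}\label{L_Comm}
Let $p \neq 2$, and let $\ph \colon l^\infty_n \to M_m^p$ be a unital
homomorphism with $\|\ph\| \leq 1+\delta$. For small $\delta$ there is
an invertible $s$ with $\|s-1\|=o(1)$ such that $s\ph(f)s^{-1}$ is
diagonal for all~$f$.
\end{lem}

\begin{proof}
For a unit vector $\xi$, write
$\langle\ph(f)\xi,J\xi\rangle=\sum_j\mu_jf_j$. Then $\sum_j\mu_j=1$ and
$\sum_j|\mu_j| \leq 1+\delta$. The triangle inequality in the plane
gives $\sum_j|\Imag\mu_j| \leq (2\delta+\delta^2)^{1/2}$. Applying
Lemma~\ref{L_Herm} to $\ph(f)$ for real $f$, we get
$\|\ph-\Delta\circ\ph\|=o(1)$.

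For $S \subset \{1,\ldots,n\}$ let $\omega_i(S)$ be the $i$-th diagonal
entry of the idempotent $\ph(\chi_S)$. Then
$|\omega_i(S)^2-\omega_i(S)|=o(1)$. So there is $\kappa=o(1)$ such that
each $\omega_i(S)$ is within $\kappa$ of a number
$\nu_i(S) \in \{0,1\}$. Once $\kappa<1/3$, the set function $\nu_i$ is
additive with total mass~$1$, so is the point mass at some~$j(i)$. The
total variation of $\omega_i-\nu_i$ is at most $4\kappa$. Thus the
unital homomorphism $\psi(f)=\diag(f_{j(1)},\ldots,f_{j(m)})$ satisfies
$\|\ph-\psi\|=o(1)$. Set
$s=\int_{\mathbb{T}^n}\psi(u)\ph(u)^{-1}\,du$. Then $\|s-1\|=o(1)$ and
$s\ph(u)=\psi(u)s$ for all $u \in \mathbb{T}^n$.
\end{proof}

The following consequence is a discrete relative of the theorem of
Alspach~\cite{Als} on almost isometric embeddings.

\begin{cor}\label{C_Isom}
Let $p \neq 2$. If $v \in M_m^p$ is invertible and
$\|v\|,\|v^{-1}\| \leq 1+\delta$, then $v$ is within $o(1)$ of an
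invertible isometry.
\end{cor}

\begin{proof}
Apply Lemma~\ref{L_Comm} to $f \mapsto v\diag(f)v^{-1}$. The matrix
$sv$ normalizes the diagonal, so is the product of a permutation matrix
and a diagonal matrix. It and its inverse have norm at most $1+o(1)$,
so its nonzero entries have absolute value $1+o(1)$. Replace them by
their phases.
\end{proof}

\begin{thm}\label{T_Stab}
For every $\ep>0$ there is $\delta>0$, depending only on $p$ and~$\ep$,
such that for every unital homomorphism $\ph \colon F \to G$ between
building blocks with $\|\ph\| \leq 1+\delta$, there is a contractive
unital homomorphism $\psi \colon F \to G$ with $\|\ph-\psi\| \leq \ep$.
\end{thm}

\begin{proof}
We may assume that $G=M_m^p$ and that $\ph$ is injective. If $p=2$, let
$h$ be the average of $\ph(u)^*\ph(u)$ over the unitary group of~$F$.
Then $(1+\delta)^{-2} \leq h \leq (1+\delta)^2$, and
$h^{1/2}\ph(\cdot)h^{-1/2}$ is a *-homomorphism.

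Suppose $p \neq 2$, and let $e_{i,j}^k$ be the matrix units of~$F$.
Apply Lemma~\ref{L_Comm} to the diagonal of~$F$. After changing $\ph$
by $o(1)$, we may assume that $\ph(e_{j,j}^k)$ is the coordinate
projection onto $l^p(X_j^k)$, for a partition $(X_j^k)_{j,k}$ of
$\{1,\ldots,m\}$. The maps
$\ph(e_{j,1}^k) \colon l^p(X_1^k) \to l^p(X_j^k)$ and $\ph(e_{1,j}^k)$
are mutually inverse and have norm at most $1+o(1)$. By
Corollary~\ref{C_Isom}, the first is within $o(1)$ of a surjective
isometry~$w_j^k$. Let $s$ act on $l^p(X_j^k)$ as $w_j^k\ph(e_{1,j}^k)$.
Since $s$ is block diagonal, $\|s-1\|=o(1)$. The homomorphism
$\psi=s\ph(\cdot)s^{-1}$ sends $e_{i,j}^k$ to $w_i^k(w_j^k)^{-1}$. So
it is isometrically equivalent to the representation
$(a_k)_k \mapsto \bigoplus_k a_k \otimes 1$ on the $l^p$ direct sum of
the spaces $l^p(\{1,\ldots,d_k\} \times X_1^k)$, which is contractive.
\end{proof}

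\section{A local characterization of spatial $L^p$ AF algebras}
\label{S_Char}

In Definition~\ref{D_Local} there is no relation between $\ep$ and the
dimension of~$F$. This is the reason for the uniformity in
Theorem~\ref{T_Stab}.

\begin{thm}\label{T_Char}
A Banach algebra is a spatial $L^p$ AF algebra if and only if it is
separable and $1$-locally spatial.
\end{thm}

\begin{proof}
Let $A$ be the limit of a spatial system $(F_n,\psi_n)$. The maps
\[
F_n \oplus \C \to F_{n+1} \oplus \C, \qquad
(a,z) \mapsto \big(\psi_n(a)+z(1-\psi_n(1)),\,z\big),
\]
are unital, and are contractive by the block diagonal form of~$\psi_n$.
Their limit is $1$-locally spatial and contains $A$ as an ideal of
codimension one.

Conversely, suppose first that $A$ is separable and satisfies the
unital form of Definition~\ref{D_Local} with $\lambda=1$. Choose a
sequence $\delta_n \in (0,1)$ decreasing to zero such that
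Theorem~\ref{T_Stab}, with $\ep=2^{-n}$, applies to homomorphisms of
norm at most $(1+\delta_n)^3$. We construct injective unital
homomorphisms $\ph_n \colon F_n \to A$ from building blocks, with
$\|\ph_n\| \leq 1+\delta_n$, whose ranges increase and have dense
union. Given $\ph_n$, choose an injective unital homomorphism
$\ph \colon F_{n+1} \to A$ with $\|\ph\|<1+\delta_{n+1}/2$ whose range
almost contains the matrix units of $\ph_n(F_n)$ and the first $n$
terms of a fixed dense sequence. With sufficiently good approximations,
Lemma~\ref{L_Near} gives $s$ as close to $1$ as we wish with
$s\ph_n(F_n)s^{-1} \subset \ph(F_{n+1})$. Take
$\ph_{n+1}=s^{-1}\ph(\cdot)s$.

By Lemma~\ref{L_Lower},
$\|\ph_{n+1}^{-1}\circ\ph_n\| \leq (1+\delta_n)^3$. So there is a
contractive unital homomorphism $\psi_n \colon F_n \to F_{n+1}$ within
$2^{-n}$ of this map, and
\[
\|\ph_{n+1}\circ\psi_n-\ph_n\| \leq 2^{1-n}.
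\]
Let $B$ be the limit of the spatial system $(F_n,\psi_n)$, and write
$\psi_{m,n} \colon F_n \to F_m$ for its connecting maps. The limit
$\Phi_n=\lim_m\ph_m\circ\psi_{m,n}$ exists in norm, and
$\|\Phi_n-\ph_n\| \leq 2^{2-n}$. By Lemma~\ref{L_Lower},
$\|\Phi_n(x)\|=\lim_m\|\psi_{m,n}(x)\|$. Hence the maps $\Phi_n$ define
an isometric homomorphism $\Phi \colon B \to A$. If
$a \in \ph_k(F_k)$, then for $n \geq k$ we have $a=\ph_n(x_n)$ with
$\|x_n\| \leq 4\|a\|$, so $\Phi_n(x_n) \to a$. Thus $\Phi$ is
surjective.

Finally, a closed ideal of codimension one in $B$ is the kernel of a
character. It is the direct limit of the kernels of the induced
characters of the~$F_n$. Each of these is obtained by deleting a
summand~$\C$, and the restricted connecting maps are again
isometrically similar to block diagonal maps. So the ideal is a spatial
$L^p$ AF algebra.
\end{proof}

\section{Irreducible representations and their defects}\label{S_Def}

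In an irreducible representation of a C*-algebra, any unit vector can
be moved approximately to any other by a contraction. We turn the
failure of this property into an isomorphism invariant.

\begin{dfn}\label{D_Defect}
Let $A$ be a unital Banach algebra. An \emph{$l^p$-irreducible
representation} of $A$ is a bounded unital homomorphism
$\pi \colon A \to L(E)$, with $E$ isomorphic to $l^p$, which has no
nontrivial closed invariant subspaces. For an algebra norm $\nu$
equivalent to the norm of~$A$, and nonzero $\xi,\eta \in E$, set
\[
N_\nu(\eta,\xi)=\inf\big\{r>0 \colon
 \eta \in \overline{\{\pi(a)\xi \colon \nu(a) \leq r\}}\big\}
 \in (0,\infty].
\]
The \emph{defect} of $\pi$ is
\[
d(\pi)=\frac14\,\inf_\nu\,\sup_{\xi,\eta \neq 0}\,
 \log\big(N_\nu(\eta,\xi)N_\nu(\xi,\eta)\big).
\]
We let $\Def_p(A)$ be the set of nonzero defects of $l^p$-irreducible
representations of~$A$.
\end{dfn}

Two representations are \emph{equivalent} if they are intertwined by a
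bounded invertible operator. Equivalent representations have the same
defect, and isomorphic Banach algebras have the same set $\Def_p$.
Given~$\nu$, the formula
$|\xi|_\nu=\sup\{\|\pi(a)\xi\| \colon \nu(a) \leq 1\}$ defines an
equivalent norm on $E$ such that
\begin{equation}\label{Eq_Module}
|\pi(a)\xi|_\nu \leq \nu(a)|\xi|_\nu.
\end{equation}
Hence $|\eta|_\nu \leq N_\nu(\eta,\xi)|\xi|_\nu$, and so
$d(\pi) \geq 0$.

\begin{ntn}\label{N_Brat}
Fix a Bratteli diagram with finite vertex sets $V_0=\{v_0\}$,
$V_1,V_2,\ldots$, in which every vertex emits an edge and is reachable
from~$v_0$. Let $X$ be the compact space of infinite paths
$y=(y_1,y_2,\ldots)$ from~$v_0$, where $y_j$ is an edge from $V_{j-1}$
to~$V_j$. Write $y|_n=(y_1,\ldots,y_n)$. Let $O(y)$ be the countable
set of paths which eventually agree with~$y$.

For $v \in V_n$ let $X_n(v)$ be the set of paths from $v_0$ to~$v$. Set
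$F_n=\bigoplus_{v \in V_n}L(l^p(X_n(v)))$, with matrix units
$e_{u,u'}$, and write $a_v$ for the components of $a \in F_n$. Embed
$F_n$ in $F_{n+1}$ by $e_{u,u'}=\sum_f e_{uf,u'f}$. Let
$F_\infty=\bigcup_nF_n$, call its norm $\|\cdot\|_0$, and let $D$ be
its completion. This is a spatial $L^p$ AF algebra with the same
invariant as the AF C*-algebra of the diagram.

The diagonal matrices are the locally constant functions on~$X$, so
$C(X) \subset D$. The algebra $F_\infty$ acts on finitely supported
functions on $X$ by $e_{u,u'}\delta_{u'z}=\delta_{uz}$, with
$e_{u,u'}\delta_y=0$ if $y$ does not begin with~$u'$. This gives the
\emph{standard representation} of $D$ on $l^p(O(x))$ for each $x\in X$.
\end{ntn}

\begin{lem}\label{L_Irr}
Let $\rho \colon D \to L(E)$ be an $l^p$-irreducible representation.
\begin{enumerate}
\item\label{Irr_1}
If there are $x \in X$ and $\xi_0 \neq 0$ with
$\rho(f)\xi_0=f(x)\xi_0$ for all $f \in C(X)$, then $\rho$ is
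equivalent to the standard representation on $l^p(O(x))$.
\item\label{Irr_2}
If $p \neq 2$, such $x$ and $\xi_0$ exist.
\item\label{Irr_3}
There is an equivalent norm $|\cdot|$ on $E$ such that whenever
$|\eta| \leq |\xi|$, the vector $\eta$ is in the closure of
$\{\rho(a)\xi \colon \|a\|_0 \leq 1\}$. If $p=2$, this holds for any
unital C*-algebra in place of~$D$, with a Hilbert space norm for which
$\rho$ is a *-representation.
\end{enumerate}
\end{lem}

\begin{proof}
For~(\ref{Irr_1}), let $\alpha$ be a finitely supported function on
$O(x)$. Choose $n$ such that all paths in its support agree with $x$
after level~$n$, and set
\[
c=\sum_y\alpha_ye_{y|_n,\,x|_n}, \qquad U\alpha=\rho(c)\xi_0.
\]
Since $\rho(e_{x|_m,x|_m})\xi_0=\xi_0$ for all~$m$, this does not
depend on~$n$, and $U$ intertwines the actions of $F_\infty$. We have
$\|c\|_0=\|\alpha\|_p$, and there is a row matrix $b$ of norm~$1$ with
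$bc=\|\alpha\|_p\,e_{x|_n,x|_n}$. Therefore
\[
\|\rho\|^{-1}\|\xi_0\|\,\|\alpha\|_p \leq \|U\alpha\|
 \leq \|\rho\|\,\|\xi_0\|\,\|\alpha\|_p.
\]
So $U$ extends to an intertwiner with nonzero closed range, which must
be~$E$.

For~(\ref{Irr_2}), first let $p<2$. Every bounded operator
$C(X) \to l^p$ is $2$-summing (Theorem~3.5 of~\cite{DJT}), so factors
through a Hilbert space, and is therefore compact by Pitt's theorem.
Applying this to $f \mapsto \rho(f)\xi$, we see that the image of the
unitary group of $C(X)$ has relatively compact orbits in~$E$. Its
strong closure is thus a compact abelian group~$G$. By the Peter-Weyl
theorem, $Q=\int_G\overline{\chi(g)}\,g\,dg$ is nonzero for some
character~$\chi$. Unitaries span $C(X)$, so there is $x \in X$ with
$\rho(f)Q=Q\rho(f)=f(x)Q$ for all~$f$. Take $\xi_0$ in the range
of~$Q$. If $p>2$, apply this argument to $f \mapsto \rho(f)^*$ on $E^*$
and take the adjoint of~$Q$.

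For~(\ref{Irr_3}) with $p \neq 2$, we may assume that $\rho$ is a
standard representation, and use the $l^p$ norm. By density, it
suffices to consider finitely supported $\xi$ and~$\eta$. All paths in
their supports agree after some level~$n$, and a rank one contraction
in a summand of $F_n$ sends $\xi$ to~$\eta$. For $p=2$, a bounded
representation of a C*-algebra on a Hilbert space which has a cyclic
vector is similar to a *-representation~\cite{Haa}. Now use
irreducibility and the Kaplansky density theorem.
\end{proof}

\begin{cor}\label{C_Empty}
We have $\Def_p(D)=\varnothing$, and $\Def_2(C)=\varnothing$ for every
unital C*-algebra~$C$.
\end{cor}

\begin{proof}
For the given norm $\nu$, Lemma~\ref{L_Irr}(\ref{Irr_3}) gives
$N_\nu(\eta,\xi) \leq |\eta|/|\xi|$.
\end{proof}

\section{Weighted AF algebras}\label{S_Weight}

We now put weights like~(\ref{Eq_Ising}) on a Bratteli diagram. The
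following known property of AF algebras provides enough edges.

\begin{lem}\label{L_Chain}
Let $C$ be a unital AF C*-algebra which is not of type~I, and let
$N_1,N_2,\ldots \in \N$. After telescoping a Bratteli diagram for~$C$,
there are $v_n \in V_n$ such that at least $N_n$ edges go from
$v_{n-1}$ to~$v_n$, for all $n \geq 1$.
\end{lem}

\begin{proof}
There is a nonzero quotient $Q$ of $C$ with no nonzero abelian elements
(see 6.1.1 of~\cite{Ped}). Call a vertex alive if its summand has
nonzero image in~$Q$; thus $v_0$ is alive. Let $v$ be alive, and let
$e$ be the image of a minimal projection in its summand. Then $eQe$ is
not commutative. It is the closure of an increasing union of direct
sums of matrix algebras, whose sizes are the numbers of paths from $v$
to the alive vertices at a given later level. So there are at least two
paths from $v$ to some alive vertex. Iterate and telescope.
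\end{proof}

\begin{ntn}\label{N_Marks}
Fix $\theta>0$ and a nonempty compact totally disconnected set
$Z \subset (0,\theta]$. For each $n$ choose a finite partition
$\mathcal{P}_n$ of $Z$ into clopen sets of diameter at most $1/n$. Fix
a diagram as in Notation~\ref{N_Brat}, with vertices $v_n \in V_n$ and
distinct edges
\[
f_n^{+1}, \qquad f_n^{-1}, \qquad f_n^P \quad (P \in \mathcal{P}_n)
\]
from $v_{n-1}$ to~$v_n$. The edges $f_n^{\pm1}$ are called
\emph{marks}, and we set $\sigma(f_n^{\pm1})=\pm1$. Set $I(f_n^P)=P$,
and $I(f)=\varnothing$ for all other edges~$f$. For $t \in Z$ let
$o^t \in X$ be the unique path with $t \in I(o^t_n)$ for all~$n$. The
sets $O(o^t)$ are infinite and pairwise disjoint.
\end{ntn}

\begin{dfn}\label{D_Weighted}
Let $\mathbf{K}=(K_1,K_2,\ldots)$ be a nondecreasing sequence of closed
subsets of~$Z$. For a path $y$ with finitely many marks, finite or
infinite and starting at any level, set
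\[
H(y)=\sum_{(k,l)}\sigma(y_k)\sigma(y_l)
 \max\Big(K_k \cap \bigcap_{k<j<l}I(y_j)\Big).
\]
The sum is over the pairs of levels $k<l$ of consecutive marks of~$y$,
and $\max\varnothing=0$. Let $Y \subset X$ be the set of paths with
finitely many marks. Let $l^p(Y,e^{pH})$ be the weighted $l^p$ space in
which $\|\delta_y\|=e^{H(y)}$. We define $A_{\mathbf{K}}$ to be the
closure of $F_\infty$ in $L(l^p(Y,e^{pH}))$, and write $\|\cdot\|$ for
its norm.
\end{dfn}

Boundedness of the operators in $F_\infty$ is part of
Lemma~\ref{L_Norm} below. The example in the introduction is the case
of one vertex and three edges at each level, with $Z=K_k=\{\theta\}$.

Every vertex emits an edge which is not a mark, so $Y$ is dense in~$X$.
Hence $C(X)$ is contained isometrically in~$A_{\mathbf{K}}$. For a
concatenation $uz$ of paths, set
\[
W(u,z)=H(uz)-H(u)-H(z).
\]
This is the single term of $H(uz)$ which joins the last mark of $u$ to
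the first mark of~$z$, and is zero if either has no marks. In
particular, $|W(u,z)| \leq \theta$. Let $h_n \in F_n$ be the function
$h_n(y)=e^{H(y|_n)}$, and define
\[
\ph_n \colon F_n \to A_{\mathbf{K}}, \qquad \ph_n(a)=h_n^{-1}ah_n.
\]
For $1 \leq n<m$ define a diagonal element of $F_m$ by
\[
\beta_{n,m}(y)=\max\Big(K_n \cap \bigcap_{n<j \leq m}I(y_j)\Big).
\]

\begin{lem}\label{L_Norm}
Let $n \geq 1$ and $a \in F_n$.
\begin{enumerate}
\item\label{Norm_1}
$\|a\|_0 \leq \|\ph_n(a)\| \leq e^{2\theta}\|a\|_0$.
\item\label{Norm_2}
If $m>n$, $\gamma>0$, and $q$ is the characteristic function of
$\{y \colon \beta_{n,m}(y)<\gamma\}$, then
$\|\ph_m(a)q\| \leq e^{2\gamma}\|a\|_0$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $z$ be an infinite path with finitely many marks which starts at a
vertex $v \in V_n$. Call the span of
$\{\delta_{uz} \colon u \in X_n(v)\}$ the block of~$z$. The space
$l^p(Y,e^{pH})$ is the $l^p$ direct sum of these blocks. Let
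$m \geq n$, and set $z'=(z_{n+1},\ldots,z_m)$. The operator $\ph_m(a)$
preserves the block of~$z$. In the normalized basis
$e^{-H(uz)}\delta_{uz}$, its $(u,u')$ entry is
\[
a_{u,u'}\exp\big(H(uz)-H(uz')-H(u'z)+H(u'z')\big).
\]
That is, its matrix is
\begin{equation}\label{Eq_Block}
wa_vw^{-1}, \qquad \text{where} \qquad
w=\diag\big(e^{W(u,z)-W(u,z')}\big)_{u \in X_n(v)}.
\end{equation}

If $m=n$, then $W(u,z')=0$, so $\|w\|,\|w^{-1}\| \leq e^\theta$. Each
vertex is the start of some $z$ with no marks, and for this $z$ we have
$w=1$. This proves~(\ref{Norm_1}).

For~(\ref{Norm_2}), note that $\beta_{n,m}$ is constant on each block.
If $z'$ contains a mark, then $w=1$. Otherwise $W(u,z')=0$, and
$|W(u,z)| \leq \beta_{n,m}(uz)$ because $K_k \subset K_n$ for
$k \leq n$. So $\|w\|,\|w^{-1}\| \leq e^\gamma$ on all blocks on which
$q \neq 0$.
\end{proof}

\begin{prp}\label{P_Basic}
The algebra $A_{\mathbf{K}}$ is a separable unital $L^p$ operator
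algebra with the following properties.
\begin{enumerate}
\item\label{Basic_1}
It is $e^{2\theta}$-locally spatial, and
$\Ell(A_{\mathbf{K}}) \cong \Ell(D)$.
\item\label{Basic_2}
It is amenable, with amenability constant at most $e^{4\theta}$.
\item\label{Basic_3}
Every nonzero closed ideal has nonzero intersection with $F_\infty$.
\item\label{Basic_4}
If $K_k=K'_k$ for all $k \geq k_0$, then the identity map of $F_\infty$
extends to an isomorphism $A_{\mathbf{K}} \to A_{\mathbf{K}'}$.
\end{enumerate}
\end{prp}

\begin{proof}
Part~(\ref{Basic_1}) follows from Lemma~\ref{L_Norm}(\ref{Norm_1}) and
continuity of $\Ell$, since $\ph_n(F_n)=F_n$ and $\Ell(F_n)$ does not
depend on the norm.

For~(\ref{Basic_2}), let $G_n \subset F_n$ be the finite group of
signed permutation matrices, which spans~$F_n$. The tensor
\[
\frac{1}{|G_n|}\sum_{g \in G_n}\ph_n(g) \otimes \ph_n(g^{-1})
\]
has projective norm at most $e^{4\theta}$, commutes with $F_n$ for the
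usual bimodule structure, and is sent to $1$ by multiplication. These
tensors form a bounded approximate diagonal, which gives amenability
(Theorem~2.2.4 of~\cite{Run}).

For~(\ref{Basic_3}), let $J$ be a closed ideal with
$J \cap F_\infty=0$. Apply Lemma~\ref{L_Lower} to the composition of
$\ph_n$ with the quotient map. With Lemma~\ref{L_Norm}(\ref{Norm_1}),
it gives $\|b\| \leq e^{6\theta}\|b+J\|$ for all $b \in F_\infty$. This
extends to $A_{\mathbf{K}}$ by continuity, so $J=0$.

In~(\ref{Basic_4}), the two functions $H$ differ by at most
$k_0\theta$, so the two weighted norms are equivalent.
\end{proof}

\section{Defects of weighted AF algebras}\label{S_Comp}

We keep the notation of Section~\ref{S_Weight} and set
$K_\infty=\bigcup_kK_k$. Our aim is to prove that
$\Def_p(A_{\mathbf{K}})=K_\infty$.

For $t \in Z$, let $\pi_t$ be the representation of $A_{\mathbf{K}}$ on
the invariant subspace $l^p(O(o^t),e^{pH})$. It is $l^p$-irreducible.
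Indeed, $\pi_t(e_{y|_n,y|_n})$ converges strongly to the coordinate
projection at~$y$. So a nonzero closed invariant subspace contains one
of the vectors~$\delta_y$, and hence all of them.

The first proposition says that no change of norm can remove the
interaction between distant marks.

\begin{prp}\label{P_Lower}
If $t \in K_\infty$, then $d(\pi_t) \geq t$.
\end{prp}

\begin{proof}
Let $\nu$ be an equivalent algebra norm on $A_{\mathbf{K}}$, and
suppose that $R$ is a real number with
$N_\nu(\eta,\xi)N_\nu(\xi,\eta)<R$ for all nonzero $\xi$ and~$\eta$. We
must show that $\log R \geq 4t$. We suppress $\pi_t$, and write
$|\cdot|$ for the norm in~(\ref{Eq_Module}). Choose $M$ such that
$M^{-1}\|\xi\| \leq |\xi| \leq M\|\xi\|$ for all~$\xi$.

For a finitely supported function $u \colon \N \to \{-1,0,1\}$, let
$y(u)$ be the path obtained from $o^t$ by replacing its $k$-th edge
with $f_k^{u(k)}$ whenever $u(k) \neq 0$. Set
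\[
\xi_u=\delta_{y(u)} \qquad \text{and} \qquad
\Psi(u)=\log|\xi_u|+\log|\xi_{-u}|.
\]
Since $H(y(-u))=H(y(u))$, we have
\begin{equation}\label{Eq_Psi}
|\Psi(u)-2H(y(u))| \leq 2\log M.
\end{equation}

We claim that for every $u$ there is an integer $n(u)$, beyond the
support of~$u$, such that for every finitely supported
$w \colon \N \to \{-1,0,1\}$ vanishing on $\{1,\ldots,n(u)\}$,
\begin{equation}\label{Eq_Claim}
\Psi(u+w)-\Psi(u-w) \leq \log R.
\end{equation}
Choose $\alpha>N_\nu(\xi_u,\xi_{-u})$ and
$\alpha'>N_\nu(\xi_{-u},\xi_u)$ with $\alpha\alpha'<R$. Choose $\ep>0$
such that $\kappa=M^2e^{2\theta}\ep$ satisfies $\kappa<1$ and
$\alpha\alpha' \leq (1-\kappa)^2R$. By density of $F_\infty$, there are
$n$ beyond the support of $u$ and $a,a' \in F_n$ with
$\nu(a) \leq \alpha$, $\nu(a') \leq \alpha'$,
\[
\|a\xi_{-u}-\xi_u\| \leq \ep\|\xi_u\|, \qquad \text{and} \qquad
\|a'\xi_u-\xi_{-u}\| \leq \ep\|\xi_{-u}\|.
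\]
Let $w$ vanish on $\{1,\ldots,n\}$. Let $z^0$ and $z$ be the parts of
$o^t$ and $y(w)$ after level~$n$; both start at~$v_n$. The linear map
$S \colon \delta_{xz^0} \mapsto \delta_{xz}$, from the block of $z^0$
to the block of~$z$, commutes with~$F_n$ and sends $\xi_{\pm u}$ to
$\xi_{\pm u+w}$. Since $H(xz)-H(xz^0)=H(z)+W(x,z)$, it multiplies the
norm of every vector by a factor between $e^{H(z)-\theta}$ and
$e^{H(z)+\theta}$. Therefore
\[
\|a\xi_{-u+w}-\xi_{u+w}\| \leq e^{2\theta}\ep\|\xi_{u+w}\|.
\]
By~(\ref{Eq_Module}), it follows that
$(1-\kappa)|\xi_{u+w}| \leq \alpha|\xi_{-u+w}|$. Using $a'$ and $-w$ in
the same way gives $(1-\kappa)|\xi_{-u-w}| \leq \alpha'|\xi_{u-w}|$.
Multiplying these inequalities proves~(\ref{Eq_Claim}), with $n(u)=n$.

Now choose $k_1$ with $t \in K_{k_1}$. Inductively, set
$u_j=\sum_{i=1}^j(-1)^i\chi_{\{k_i\}}$ and choose $k_{j+1}>n(u_j)$. Fix
$r \geq 2$, and for $1 \leq j \leq r$ set
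$w_j=(-1)^j\sum_{i=j+1}^r\chi_{\{k_i\}}$. For $j<r$ we have
$u_j-w_j=u_{j+1}+w_{j+1}$. Summing~(\ref{Eq_Claim}) over $j<r$ gives
\[
\Psi(u_1+w_1)-\Psi(u_r) \leq (r-1)\log R.
\]
The $r$ marks of $y(u_1+w_1)$ all have the same sign, and those of
$y(u_r)$ alternate. All the maxima occurring in $H$ for these paths are
at least~$t$. Hence $H(y(u_1+w_1)) \geq (r-1)t$ and
$H(y(u_r)) \leq -(r-1)t$. By~(\ref{Eq_Psi}),
\[
4(r-1)t-4\log M \leq (r-1)\log R.
\]
Divide by $r-1$ and let $r \to \infty$.
\end{proof}

For the upper bound we must account for all $l^p$-irreducible
representations. We relate them to representations of~$D$.

\begin{lem}\label{L_Untwist}
Let $\pi \colon A_{\mathbf{K}} \to L(E)$ be $l^p$-irreducible. For
$a \in F_\infty$, the strong limit $\rho(a)=\lim_m\pi(\ph_m(a))$
exists. It defines an $l^p$-irreducible representation of $D$ which
agrees with $\pi$ on $C(X)$. If two representations $\pi$ and $\pi'$
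give equivalent representations of~$D$, then they are equivalent.
\end{lem}

\begin{proof}
Let $e_{u,u'} \in F_n$ be a matrix unit. For $m \geq n$ we have
$\ph_m(e_{u,u'})=e_{u,u'}g_m$, where $g_m \in C(X)$ is equal to $1$ on
paths which do not begin with~$u'$, and
\[
g_m(u'z)=\exp\big(H(u')-H(u)+W(u',z')-W(u,z')\big),
\qquad z'=(z_{n+1},\ldots,z_m).
\]
The functions $g_m$ and $g_m^{-1}$ are uniformly bounded. For $m>n$,
the difference $g_m-g_{m-1}$ is supported on paths whose first mark
after level $n$ is at level~$m$. These supports are disjoint. So for
every $\xi \in E$, the series $\sum_m\pi(g_m-g_{m-1})\xi$ is weakly
unconditionally Cauchy. Since $E$ contains no copy of~$c_0$, it
converges, by the Bessaga-Pe{\l}czy\'nski theorem (Theorem~2.4.11
of~\cite{AK}). Thus $\pi(g_m)$ converges strongly. So does
$\pi(g_m^{-1})$, by the same argument, and the two limits are mutually
inverse.

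It follows that $\rho$ is defined on $F_\infty$. By
Lemma~\ref{L_Norm}(\ref{Norm_1}), it is a unital homomorphism with
$\|\rho(a)\| \leq e^{2\theta}\|\pi\|\,\|a\|_0$, so it extends to~$D$.
It agrees with $\pi$ on $C(X)$ because $\ph_m$ fixes diagonal matrices.
Moreover, in the strong topology,
\[
\pi(e_{u,u'})=\lim_m\rho(e_{u,u'}g_m^{-1}).
\]
So closed subspaces invariant for $\rho$ are invariant for~$\pi$, and
an operator which intertwines $\rho$ and $\rho'$ also intertwines $\pi$
and~$\pi'$.
\end{proof}

\begin{prp}\label{P_Upper}
Let $\pi$ be an $l^p$-irreducible representation of $A_{\mathbf{K}}$.
Either $d(\pi)=0$, or there is $t \in K_\infty$ such that $\pi$ is
equivalent to $\pi_t$ and $d(\pi) \leq t$. Moreover,
$d(\pi_t) \leq t$ for every $t \in K_\infty$.
\end{prp}

\begin{proof}
Define $\beta \colon X \to \{0\} \cup K_\infty$ by $\beta(y)=t$ if
$t \in K_\infty$ and $y \in O(o^t)$, and $\beta(y)=0$ if there is no
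such~$t$. The functions $\beta_{n,m}$ decrease with~$m$, and
compactness gives
\begin{equation}\label{Eq_Beta}
\beta=\sup_n\,\lim_m\beta_{n,m}.
\end{equation}
So $\beta$ is a Borel function, and it is constant on each set $O(y)$.

Let $\rho$ be as in Lemma~\ref{L_Untwist}, and give $E$ the norm
$|\cdot|$ of Lemma~\ref{L_Irr}(\ref{Irr_3}). We claim that
$\rho|_{C(X)}$ is given by a strongly countably additive spectral
measure concentrated on $\beta^{-1}(t)$, for some
$t \in \{0\} \cup K_\infty$. If $p \neq 2$, then $\rho$ is equivalent
to a standard representation by Lemma~\ref{L_Irr}, and the claim is
immediate. If $p=2$, extend the *-representation $\rho|_{C(X)}$ to
bounded Borel functions. For such a function~$f$, let $f'(uz)=f(u'z)$,
with $f'=0$ on paths which do not begin with~$u$. The relation
$\rho(e_{u,u'})\rho(f)=\rho(f')\rho(e_{u,u'})$ holds for
continuous~$f$, and hence for bounded Borel~$f$. It shows that
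$\rho(\beta)$ commutes with $\rho(D)$. So $\rho(\beta)$ is a
scalar~$t$, which proves the claim.

Suppose $t>0$. Then $\beta^{-1}(t)=O(o^t)$ is countable, so the
spectral measure has an atom there. By Lemma~\ref{L_Irr}(\ref{Irr_1}),
$\rho$ is equivalent to the standard representation on $l^p(O(o^t))$.
The representation of $D$ obtained from $\pi_t$ has the eigenvector
$\delta_{o^t}$, so it is also equivalent to this standard
representation. By Lemma~\ref{L_Untwist}, $\pi$ is equivalent
to~$\pi_t$. Note also that if $\pi=\pi_{t'}$ with $t' \in K_\infty$,
then $t=t'$.

It remains to show that $d(\pi) \leq t$, whether or not $t=0$. Let
$\gamma>t$, and let $a \in F_n$ satisfy $\|a\|_0 \leq 1$. For $m>n$ let
$q_m$ be the characteristic function of
$\{y \colon \beta_{n,m}(y)<\gamma\}$. By~(\ref{Eq_Beta}), $q_m \to 1$
pointwise on $\beta^{-1}(t)$, so $\pi(q_m) \to 1$ strongly. Therefore
$\pi(\ph_m(a)q_m) \to \rho(a)$ strongly, while
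$\|\ph_m(a)q_m\| \leq e^{2\gamma}$ by Lemma~\ref{L_Norm}(\ref{Norm_2}).
With $\nu=\|\cdot\|$, Lemma~\ref{L_Irr}(\ref{Irr_3}) now gives
$N_\nu(\eta,\xi) \leq e^{2\gamma}|\eta|/|\xi|$ for all nonzero $\xi$
and~$\eta$. Hence $d(\pi) \leq \gamma$.
\end{proof}

\begin{thm}\label{T_Defect}
We have $\Def_p(A_{\mathbf{K}})=\bigcup_kK_k$.
\end{thm}

\begin{proof}
By Propositions \ref{P_Lower} and~\ref{P_Upper}, $d(\pi_t)=t$ for
$t \in K_\infty$, and every $l^p$-irreducible representation with
nonzero defect is equivalent to one of these.
\end{proof}

\section{Classification of locally spatial algebras}\label{S_Class}

We can now prove the main theorems. By Theorem~\ref{T_Char} and
Corollary~9.12 of~\cite{PV}, a separable $1$-locally spatial algebra
has unique $L^p$ operator matrix norms when $p \neq 2$. For $p=2$ we
use the C* matrix norms.

\begin{thm}\label{T_Class}
Let $p \in [1,\infty)$, and let $A$ and $B$ be separable $1$-locally
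spatial Banach algebras. The following are equivalent:
\begin{enumerate}
\item $\Ell(A) \cong \Ell(B)$.
\item $A$ and $B$ are isomorphic as rings.
\item $A$ and $B$ are isomorphic as Banach algebras.
\item $A$ and $B$ are isometrically isomorphic.
\item $A$ and $B$ are completely isometrically isomorphic.
\end{enumerate}
Every isomorphism $\Ell(A) \to \Ell(B)$ is induced by a completely
isometric isomorphism.
\end{thm}

\begin{proof}
By Theorem~\ref{T_Char}, both algebras are spatial $L^p$ AF algebras.
For these algebras the statement is Theorems 10.20 and 10.22
of~\cite{PV} when $p \neq 2$, and Elliott's theorem~\cite{Ell} when
$p=2$.
\end{proof}

Let $\Omega=(\{0,1\}^{\N})^{\N}$. Recall that $E_1$ is the equivalence
relation on $\Omega$ in which $\omega \mathrel{E_1} \omega'$ means that
$\omega_j=\omega'_j$ for all but finitely many~$j$. It has continuum
many classes.

\begin{thm}\label{T_Wild}
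Let $p \in [1,\infty)$, let $\lambda>1$, and let $C$ be a separable AF
C*-algebra which is not of type~I. There is a family
$(A_\omega)_{\omega \in \Omega}$ of separable amenable $L^p$ operator
algebras such that:
\begin{enumerate}
\item\label{Wild_1}
Each $A_\omega$ is $\lambda$-locally spatial, and
$\Ell(A_\omega) \cong \Ell(C)$.
\item\label{Wild_2}
$A_\omega \cong A_{\omega'}$ as Banach algebras if and only if
$\omega \mathrel{E_1} \omega'$.
\item\label{Wild_3}
No $A_\omega$ is isomorphic to a spatial $L^p$ AF algebra. If $p=2$, no
$A_\omega$ is isomorphic to a C*-algebra.
\item\label{Wild_4}
If $C$ is unital, or simple, then so is each~$A_\omega$. If $C$ is UHF,
then each $A_\omega$ is the closure of an increasing union of unital
full matrix algebras.
\item\label{Wild_5}
The $A_\omega$ are completions of one algebra of countable dimension,
in norms such that $\omega \mapsto \|a\|_\omega$ is Borel for every~$a$.
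\end{enumerate}
\end{thm}

\begin{proof}
First let $C$ be unital. Choose $\theta>0$ with
$e^{2\theta} \leq \lambda$, and identify $\Omega$ homeomorphically with
a Cantor set $Z \subset (0,\theta]$. Lemma~\ref{L_Chain} gives a
diagram for $C$ as in Notation~\ref{N_Marks}. If $C$ is UHF, we take it
to have one vertex at each level. Set
\[
K_k(\omega)=\{\omega' \in \Omega \colon
 \omega'_j=\omega_j \text{ for all } j \geq k\},
\]
and let $A_\omega=A_{\mathbf{K}(\omega)}$. Amenability
and~(\ref{Wild_1}) are in Proposition~\ref{P_Basic}. If
$\omega \mathrel{E_1} \omega'$, then $K_k(\omega)=K_k(\omega')$ for all
large~$k$, so $A_\omega \cong A_{\omega'}$ by
Proposition~\ref{P_Basic}(\ref{Basic_4}). By Theorem~\ref{T_Defect},
$\Def_p(A_\omega)$ is the $E_1$ class of~$\omega$. This gives the
converse, and so~(\ref{Wild_2}).

A spatial $L^p$ AF algebra isomorphic to $A_\omega$ would have
invariant $\Ell(C)$, and so would be isomorphic to~$D$. Since
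$\Def_p(A_\omega) \neq \varnothing$, part~(\ref{Wild_3}) follows from
Corollary~\ref{C_Empty}. If $C$ is simple then $F_\infty$ is simple, so
(\ref{Wild_4}) follows from Proposition~\ref{P_Basic}(\ref{Basic_3}).

For~(\ref{Wild_5}), use~(\ref{Eq_Block}) with $m=n$. The matrix $w$
there depends on $z$ only through its initial vertex and its part up to
the first mark. So $\|a\|_\omega$ is a countable supremum of continuous
functions of finitely many numbers $\max(K_k(\omega) \cap P)$, with
$P \subset Z$ clopen. These numbers are upper semicontinuous
in~$\omega$, because
$\{(\omega,\omega') \colon \omega' \in K_k(\omega)\}$ is compact.

If $C$ is not unital, carry out the construction for its unitization,
and let $\chi$ be the character of the unitization with kernel~$C$. Its
restriction to $F_\infty$ is contractive for every algebra norm, since
it is so on each finite dimensional algebra~$F_n$. Let $A_\omega$ be
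the kernel of its extension to $A_{\mathbf{K}(\omega)}$. This is the
closure of $F_\infty \cap \ker(\chi)$, so it has invariant $\Ell(C)$.
Its unitization is isomorphic to $A_{\mathbf{K}(\omega)}$, so it is
amenable (Section~2.3 of~\cite{Run}). The isomorphisms of
Proposition~\ref{P_Basic}(\ref{Basic_4}) preserve these kernels.
Conversely, an isomorphism of $A_\omega$ with $A_{\omega'}$, with the
corresponding kernel in~$D$, or with a C*-algebra extends to the
unitizations. This gives (\ref{Wild_2}) and~(\ref{Wild_3}). Parts
(\ref{Wild_4}) and~(\ref{Wild_5}) follow as before, using
$F_\infty \cap \ker(\chi)$.
\end{proof}

\begin{cor}
Separable $\lambda$-locally spatial algebras are classified up to
isomorphism by $\Ell$ if and only if $\lambda=1$. For $\lambda>1$,
isomorphism of the algebras $A_\omega$ is not Borel reducible to the
orbit equivalence relation of any Borel action of a Polish group. In
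particular, neither countable structures nor separable C*-algebras
provide Borel complete invariants for them.
\end{cor}

\begin{proof}
Combine Theorems \ref{T_Class} and~\ref{T_Wild} with the theorem of
Kechris and Louveau~\cite{KL} that $E_1$ is not Borel reducible to any
such orbit equivalence relation. Isomorphism of countable structures is
an orbit equivalence relation, and isomorphism of separable C*-algebras
is Borel reducible to one~\cite{EFP}.
\end{proof}

Taking $p=2$ answers the question of~\cite{CFO}.

\begin{cor}
For every $\ep>0$ there is a simple separable unital closed subalgebra
of $L(l^2)$ which is amenable, with amenability constant less than
$1+\ep$, and which is not isomorphic to any C*-algebra.
\end{cor}

\begin{proof}
Take the algebra defined by~(\ref{Eq_Ising}), with $p=2$ and
$e^{4\theta}<1+\ep$. It is simple and amenable, with the required
constant, by Proposition~\ref{P_Basic}. Its set of defects is
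$\{\theta\}$ by Theorem~\ref{T_Defect}. Apply Corollary~\ref{C_Empty}.
\end{proof}

\end{document}
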